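\documentclass[final]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\pol}{\mathbb P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\REF}{\operatorname{REFINE}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Optimal adaptivity for measurable coefficients]{Fully computable error bounds and instance optimal adaptivity for elliptic problems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider second-order elliptic problems whose constitutive law is strongly monotone and Lipschitz continuous in the gradient, and merely measurable in space. For finite elements of any fixed degree, an equilibrated flux gives a fully computable error estimator that is reliable and efficient without any oscillation term for the coefficient.

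We construct an adaptive method, driven by this estimator alone, that never coarsens and is instance optimal. It certifies any tolerance with at most a fixed multiple of the number of bisections needed to approximate the exact potential and flux to a comparable tolerance. No regularity or approximability of the coefficient is assumed. If the source is given in divergence form, no oscillation term appears at all. A lower bound shows that the flux cannot be left out of the comparison by any algorithm that uses the same information.
\end{abstract}
\maketitle

\section{Introduction}

Equilibrated fluxes allow the error of a finite element approximation to be bounded without unknown constants \cite{PS,LL,DM,BS,EV}. Ainsworth and Fu \cite{AF} obtained such bounds for hybridizable discontinuous Galerkin (HDG) methods. These bounds serve two purposes: they tell when a computation may stop, and where the mesh should be refined. In \cite{AF} the coefficient is constant on each element, and the quality of the resulting meshes is assessed by experiment. It remains to ask whether a guaranteed bound leads to the best possible meshes, and whether it does so in heterogeneous or nonlinear media, which no initial mesh resolves.

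Much is known when the coefficient is smooth on the elements of the initial mesh. Adaptive methods then converge at optimal rates \cite{BDD,St07,CKNS,axioms}, also with equilibrated flux estimators \cite{CDGV,BDFGPS}, and some are instance optimal for model problems \cite{DKS,KS,IP}. For HDG methods a contraction property is proved in \cite{CNZ}. For strongly monotone nonlinear problems, optimal rates have been obtained mainly for linear elements and differentiable nonlinearities \cite{GMZ,GHPS}. This theory rests on the fact that refining an element reduces its indicator or its data oscillation by a fixed factor. No such reduction holds for a coefficient that is only bounded.

For such coefficients the closest result is that of Bonito, DeVore and Nochetto \cite{BDN}; see also \cite{BCNV}. Their method first approximates the coefficient in $L^q$, where $q$ is dictated by the generally unknown integrability of $\nabla u$. The proved rate is limited by the rate of that approximation, which may be worse than the solution allows. Rough sources are treated in \cite{CDN} under an approximability assumption on the data, and the role of oscillation is analysed in \cite{KV}.

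We show that no assumption of this kind on the coefficient is needed. The main result, Theorem~\ref{thm:opt}, holds for every strongly monotone, Lipschitz continuous law $A(x,\nabla u)$ that is measurable in $x$, in every dimension and for every fixed degree. It gives a method that certifies the tolerance $\eps$ with at most $CN_{\min}(c\eps)$ bisections. Here $N_{\min}(\eps)$ is the least number of bisections after which the exact potential and flux can be approximated to accuracy $\eps$ by \emph{discontinuous} piecewise polynomials. The competitor may thus use an HDG method, hanging nodes and full knowledge of the solution. For linear symmetric problems the constant in front of the energy error can be reduced to one (Theorem~\ref{thm:one}). Theorem~\ref{thm:lower} shows that the flux must enter the comparison. To our knowledge, these are the first optimality results in which the coefficient appears only through its ellipticity bounds.

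The main idea is to give up estimator reduction. We spend a budget of $b$ bisections so that any $n$ further bisections, wherever they are made, can touch only a fraction $O(n/b)$ of the squared estimator. The refinement rule uses the weights of Binev \cite{Bi}, which go back to \cite{BD}. In adaptive methods such weights have served to approximate given functions \cite{BDD,CR}; here they are applied to the density of the error bound. The comparison with a common coarsening of two partitions is inspired by \cite{DKS}. Lemma~\ref{lem:stall} is a nonlinear counterpart of the relaxed quasi-orthogonality of Feischl \cite{Fe}, on which see also \cite{Ga,FN}.

The results have limits. The discretization is conforming and the refinement isotropic. The constants in the optimality statements depend on the ellipticity bounds, and element integrals of the data are assumed to be available exactly.

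Section~\ref{sec:pre} fixes the problem and the notation. Section~\ref{sec:est} contains the computable error bounds, and Section~\ref{sec:adapt} the adaptive method and the optimality theorems. Examples are discussed in Section~\ref{sec:ex}. All proofs are collected in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}

\subsection{Model problem}
Let $\Omega\subset\bR^d$, $d\ge2$, be a bounded Lipschitz polyhedral domain and let $f\in L^2(\Omega)$. We seek $u\in H^1_0(\Omega)$ and $\sigma\in L^2(\Omega)^d$ with
\begin{equation}\label{pde}
\sigma=A(x,\nabla u),\qquad -\nabla\cdot\sigma=f\quad\text{in }\Omega .
\end{equation}
The function $A:\Omega\times\bR^d\to\bR^d$ is measurable in $x$, and $A(\cdot,0)\in L^2(\Omega)^d$. There are known constants $0<\alpha\le\Lambda$ such that, for almost all $x$ and all $\xi,\xi'$,
\begin{equation}\label{mono}
\begin{aligned}
(A(x,\xi)-A(x,\xi'))\cdot(\xi-\xi')&\ge\alpha|\xi-\xi'|^2,\\
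|A(x,\xi)-A(x,\xi')|&\le\Lambda|\xi-\xi'| .
\end{aligned}
\end{equation}
Nothing else is assumed, and we write $A(\nabla v)$ for $A(\cdot,\nabla v)$. The setting includes $A=a(x)\xi$ with any bounded, uniformly positive definite matrix $a$, symmetric or not. A source in divergence form, and hence any source in $H^{-1}(\Omega)$, can be absorbed into $A(\cdot,0)$; in that case $f=0$.

We write $(\cdot,\cdot)_\omega$ and $\|\cdot\|_\omega$ for the $L^2(\omega)$ inner product and norm, omit the subscript if $\omega=\Omega$, and put $\tn{v}=\|\nabla v\|$. The residual of $v\in H^1_0(\Omega)$ is
\[
r(v;\phi)=(f,\phi)-(A(\nabla v),\nabla\phi)=(A(\nabla u)-A(\nabla v),\nabla\phi),\qquad\phi\in H^1_0(\Omega).
\]

\subsection{Notation and finite elements}
Let $\cT_0$ be a conforming simplicial mesh of $\Omega$, labelled for newest vertex bisection so that the matching condition of \cite{St08} holds. A \emph{partition} $\cP$ is obtained from $\cT_0$ by finitely many bisections and may have hanging nodes. It is determined by the set $\cB(\cP)$ of simplices that have been bisected, and we put
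\[
N(\cP)=\#\cB(\cP)=\#\cP-\#\cT_0 .
\]
A \emph{mesh} is a conforming partition. We use the following facts from \cite{BDD,St08}. Bisection halves the volume and produces uniformly shape-regular simplices. For each element of a mesh there is a coarsest finer mesh in which that element is bisected. If $\cT$ is reached from $\cT_0$ by $n$ operations of this kind, then
\begin{equation}\label{closure}
N(\cT)\le C_{\rm cl}\,n ,
\end{equation}
where $C_{\rm cl}$ depends only on $\cT_0$.

The diameter of a simplex $K$ is $h_K$. For an element $K$ of a mesh, $\widetilde K$ is the set of elements that touch $K$, including $K$. These are bounded in number and have volumes comparable to that of $K$.

We fix degrees $m\ge k\ge1$. For a mesh $\cT$, the space $V_\cT\subset H^1_0(\Omega)$ consists of the continuous piecewise polynomials of degree at most $k$. For a partition $\cP$, the operator $\Pi_\cP$ is the elementwise $L^2$ projection onto $\pol_m$, applied componentwise to vectors. The data are accessed only through the \emph{local integrals}
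\begin{equation}\label{local}
(A(q),q')_K,\qquad \|A(q)\|_K^2,\qquad (f,p)_K,\qquad \|f\|_K^2 ,
\end{equation}
where $q,q'\in\pol_m^d$ and $p\in\pol_m$.

The notation $X\lesssim Y$ means $X\le CY$ with $C$ depending only on $\cT_0$, $k$, $m$, $\alpha$ and $\Lambda$. We write $X\simeq Y$ if $X\lesssim Y\lesssim X$.

\subsection{The best approximation error}
For a simplex $K$ let $\beta_K(\phi)=\min_{P\in\pol_k}\|\nabla(\phi-P)\|_K$ and
\begin{equation}\label{eK}
e(K)=\beta_K(u)^2+\min_{q\in\pol_m^d}\|\sigma-q\|_K^2+h_K^2\min_{p\in\pol_m}\|f-p\|_K^2 .
\end{equation}
The best error on a partition, and the least effort needed for accuracy $\eps$, are
\[
E(\cP)=\Big(\sum_{K\in\cP}e(K)\Big)^{1/2},\qquad
N_{\min}(\eps)=\min\{N(\cP):E(\cP)\le\eps\}.
\]
The coefficient does not occur in \eqref{eK}. The last term is the usual oscillation of the source, and it vanishes if the source has been absorbed into $A$.

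If $K$ is subdivided into simplices $K_i$, then $\sum_ie(K_i)\le e(K)$, and the same holds for $\beta_K(\phi)^2$. Hence $E$ does not increase under refinement. By density it tends to zero under uniform refinement, so $N_{\min}(\eps)$ is finite for $\eps>0$.

\section{The Galerkin method and computable error bounds}\label{sec:est}

\subsection{The Galerkin formulation}
The Galerkin solution $u_\cT\in V_\cT$ satisfies $r(u_\cT;\phi)=0$ for all $\phi\in V_\cT$. We do not require it to be computed. Given any $v\in V_\cT$, let $w\in V_\cT$ solve the discrete Poisson problem
\begin{equation}\label{poisson}
(\nabla w,\nabla\phi)=r(v;\phi)\qquad\forall\phi\in V_\cT .
\end{equation}
It follows at once from \eqref{mono} that
\begin{equation}\label{alg}
\alpha\tn{u_\cT-v}\le\tn{w}\le\Lambda\min\big\{\tn{u_\cT-v},\tn{u-v}\big\},
\end{equation}
and that C\'ea's estimate $\tn{u-u_\cT}\le(\Lambda/\alpha)\min_{\phi\in V_\cT}\tn{u-\phi}$ holds.

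Let $t=\alpha/\Lambda^2$ and define Zarantonello's map \cite{Za} on $H^1_0(\Omega)$ by
\[
(\nabla Zv,\nabla\phi)=(\nabla v,\nabla\phi)+t\,r(v;\phi)\qquad\forall\phi\in H^1_0(\Omega).
\]
By \eqref{mono} it is a contraction with constant $\kappa=(1-\alpha^2/\Lambda^2)^{1/2}$. If $P_\cT$ is the $\tn{\cdot}$-orthogonal projection onto $V_\cT$, then $P_\cT Zv=v+tw$ for $v\in V_\cT$, and $u_\cT$ is the fixed point of $P_\cT Z$.

\subsection{Local flux post-processing}
For $v\in V_\cT$ put
\[
\sigma_h=\Pi_\cT A(\nabla v),\qquad f_h=\Pi_\cT f,\qquad g=\sigma_h+\nabla w .
\]
Let $\psi_z$ be the hat function of a vertex $z$, with support $\omega_z$. By \eqref{poisson}, $(g,\nabla\psi_z)=(f_h,\psi_z)$ at each interior vertex. We may therefore equilibrate $g$ as in \cite{DM,BS,EV}.

Consider the Raviart--Thomas fields $\tau\in H(\mathrm{div};\omega_z)$ whose divergence is piecewise of degree $m+1$ and whose normal component vanishes on the facets of $\partial\omega_z$ that do not contain $z$. Let $\tau_z$ minimize $\|\tau-\psi_zg\|_{\omega_z}$ among these fields, subject to
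\[
\nabla\cdot\tau=\nabla\psi_z\cdot g-\psi_zf_h .
\]
Then $\sigma_h^*=\sum_z\tau_z$ belongs to $H(\mathrm{div};\Omega)$ and $\nabla\cdot\sigma_h^*=-f_h$.

\subsection{Computable error bounds}
On each $K\in\cT$ define the density
\begin{equation}\label{rho}
\rho^2=\frac3{\alpha^2}\Big(|A(\nabla v)-\sigma_h|^2+|\sigma_h-\sigma_h^*|^2+\frac{h_K^2}{\pi^2}|f-f_h|^2\Big),
\end{equation}
and let $\eta=\eta(\cT,v)=\|\rho\|$. The integral of $\rho^2$ over any simplex contained in an element is computable from \eqref{local}. The upper bound below is of classical type. What matters later is that $\eta$ is equivalent to $E(\cT)$.

\begin{theorem}\label{thm:est}
For every mesh $\cT$ and every $v\in V_\cT$,
\begin{equation}\label{upper}
\tn{u-v}\le\eta,\qquad\|\sigma-\sigma_h\|\le2\Lambda\eta .
\end{equation}
Moreover,
\begin{equation}\label{eff}
\eta^2\lesssim\tn{u-v}^2+\|\sigma-\sigma_h\|^2+\sum_{K\in\cT}h_K^2\|f-f_h\|_K^2
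\end{equation}
and
\begin{equation}\label{equiv}
E(\cT)\lesssim\eta\lesssim E(\cT)+\tn{w}.
\end{equation}
\end{theorem}

\section{The adaptive method and its optimality}\label{sec:adapt}

\subsection{Refinement with a budget}
Let $\cT$ and $v\in V_\cT$ be given, with $\eta>0$. Consider the simplices $K$ that arise from elements of $\cT$ by bisection, including the elements themselves. The \emph{chain} of $K$ consists of $K$ and its ancestors up to and including the element of $\cT$ that contains it. Put
\[
\mu(K)=\int_K\rho^2,\qquad
\widetilde\mu(K)=\Big(\sum_{S\text{ in the chain of }K}\frac1{\mu(S)}\Big)^{-1},
\]
with $\widetilde\mu(K)=0$ if $\mu(K)=0$.

For an integer $b\ge1$, start from $\cT$ and repeat $b$ times: bisect an element of the current partition for which $\widetilde\mu$ is largest. The density $\rho$ is kept fixed throughout. Then carry out the same bisections on $\cT$ in the same order, restoring conformity after each one and skipping those already made. The resulting mesh is $\REF(\cT,v,b)$. It costs at most $b$ of the operations counted in \eqref{closure}.

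\begin{lemma}\label{lem:mark}
Let $\cT'=\REF(\cT,v,b)$, and let $U$ be a finite union of chains. Then
\[
\sum_{K\in\cT'\cap U}\mu(K)\le\frac{\#U}{b}\,\eta^2 .
\]
\end{lemma}

\subsection{The adaptive algorithm}
The input consists of a tolerance $\eps>0$ and a parameter $\lambda\ge0$ for the nonlinear iteration. There is no bulk parameter. Start with $\ell=0$ and $v=0$.
\begin{enumerate}
\item Compute $w$ and $\eta=\eta(\cT_\ell,v)$. If $\eta\le\eps$, stop and return $\cT_\ell$, $v$ and $\sigma_h$. If $\tn{w}>\lambda\eta$, replace $v$ by $v+tw$ and repeat (1). Otherwise put $v_\ell=v$ and $\eta_\ell=\eta$.
\item If $\ell=0$ or $\eta_\ell\le\zeta/2$, put $\zeta=\eta_\ell$ and $b_\ell=1$. Otherwise put $b_\ell=2b_{\ell-1}$.
\item Put $\cT_{\ell+1}=\REF(\cT_\ell,v_\ell,b_\ell)$, increase $\ell$ by one and go to (1).
\end{enumerate}
The choice $\lambda=0$ is understood to mean that (1) takes $v=u_{\cT_\ell}$. In words, the budget is doubled until the estimator has been halved, and is then reset to one.

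\subsection{Instance optimality}

\begin{theorem}\label{thm:opt}
There are positive constants $\lambda_0$, $c$ and $C$, depending only on $\cT_0$, $k$, $m$, $\alpha$ and $\Lambda$, such that the following holds for $0\le\lambda\le\lambda_0$, for all data satisfying the assumptions of Section~\ref{sec:pre}, and for all $\eps>0$.
\begin{itemize}
\item[(a)] The algorithm stops on a mesh $\cT_L$, with
\[
\tn{u-v}\le\eps,\qquad\|\sigma-\sigma_h\|\le2\Lambda\eps,\qquad N(\cT_L)\le C\,N_{\min}(c\eps).
\]
\item[(b)] For every $\ell<L$ and every partition $\cP$ with $N(\cP)\le c\,N(\cT_\ell)$,
\[
\eta_\ell\le C\,E(\cP).
\]
\item[(c)] If $\lambda>0$, the total number of Poisson problems \eqref{poisson} that are solved is at most
\[
C_\lambda\log\big(2+\eta(\cT_0,0)/\eps\big)\,\log(2\,\#\cT_L),
\]
where $C_\lambda$ depends in addition on $\lambda$.
\end{itemize}
\end{theorem}

Each Poisson problem is accompanied by $O(\#\cT_L)$ local integrals and $O(\#\cT_L\log(2\,\#\cT_L))$ further operations. No system involving the coefficient is solved when $\lambda>0$.

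For linear symmetric problems the adaptive meshes match the energy error of every much smaller mesh, and the flux enters with an arbitrarily small weight.

\begin{theorem}\label{thm:one}
Let $A(x,\xi)=a(x)\xi$ with $a$ symmetric, let $\|v\|_a=\|a^{1/2}\nabla v\|$, and let $\lambda=0$. For every $\delta>0$ there is $C_\delta$, depending only on $\delta$, $\cT_0$, $k$, $m$, $\alpha$ and $\Lambda$, such that
\[
\|u-u_{\cT_\ell}\|_a^2\le\|u-u_{\cT^*}\|_a^2+\delta E(\cT^*)^2
\]
for every mesh $\cT^*$ and every $\ell$ with $N(\cT_\ell)\ge C_\delta(N(\cT^*)+1)$.
\end{theorem}

\subsection{A lower bound for all algorithms}
One might hope to replace $N_{\min}$ by the effort needed to approximate $u$ alone. This is impossible already for the Poisson problem with a source in divergence form, that is, for $A(x,\xi)=\xi-F(x)$ and $f=0$. In this case the local integrals \eqref{local} amount to the moments of $F$ of degree at most $m$ and the norms $\|F\|_K$.

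\begin{theorem}\label{thm:lower}
Consider a deterministic algorithm that creates simplices from $\cT_0$ by bisection, and learns about $F$ only through the local integrals on simplices it has created. Suppose that for every $F\in L^2(\Omega)^d$ it stops and returns a function $v$, piecewise of degree at most $k$ on its finest partition $\cP$, with
\[
\sum_{K\in\cP}\|\nabla(u-v)\|_K^2\le\eps^2 .
\]
Then, for every $F$, it performs at least $N_{\min}(\sqrt5\,\eps)$ bisections.
\end{theorem}

The bound holds for each instance, not only in the worst case. On this class our method is therefore optimal among all such algorithms, up to constant factors in the tolerance and in the number of bisections.

\begin{remark}
The monotonicity in \eqref{mono} is used only in integrated form on $H^1_0(\Omega)$. The proofs thus apply componentwise to systems that satisfy this form. By Korn's inequality, these include elasticity with measurable moduli.
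\end{remark}

\section{Examples}\label{sec:ex}
The common refinement of several partitions needs at most the sum of their numbers of bisections. The three terms in \eqref{eK} may therefore be approximated separately. If each can be approximated at the rate $n^{-s}$ with $n$ bisections, then Theorem~\ref{thm:opt} gives $N(\cT_L)=O(\eps^{-1/s})$.

\subsection{Example 1: Resolved coefficients}
Let $A=a(x)\xi$, where $a$ is a polynomial of degree at most $m-k+1$ on each element of $\cT_0$, or let $k=1$ and $A=A(\xi)$. Choosing $q=A(\nabla P)$ in \eqref{eK} bounds the flux term by $\Lambda^2\beta_K(u)^2$. Theorem~\ref{thm:opt} then gives instance optimality for the error in $u$ and the oscillation of $f$, as in \cite{DKS}. It does so without symmetry and in any dimension.

\subsection{Example 2: An unresolved interface}
Let $A=a(x)\xi$ with $a$ arbitrary. Let $\bar a$ be any bounded piecewise polynomial of degree at most $m-k+1$. Then
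\[
\sigma-\bar a\nabla P=(a-\bar a)\nabla u+\bar a\nabla(u-P).
\]
By H\"older's inequality, the norm of the first term is at most $\|a-\bar a\|_{L^q}\|\nabla u\|_{L^p}$, where $1/p+1/q=1/2$. Hence the rates of \cite{BDN} are attained, with no knowledge of $p$.

The rate can be strictly better. Take the planar L-shaped domain of \cite{AF}, $f=1$ and $k=1$. Let $a$ take two different values inside and outside a circle lying in the interior of $\Omega$. The solution is smooth up to the circle from either side and has an $r^{2/3}$ singularity at the re-entrant corner. Thus $\nabla u\in L^p$ only for $p<6$, which forces $q>3$. The coefficient is approximated in $L^q$ at the rate $n^{-1/q}$, so the rate guaranteed by \cite{BDN} is below $1/3$.

Now take the usual partition graded towards the corner, with $O(n)$ elements. It gives $\sum e(K)=O(1/n)$ over the elements that miss the circle. Bisect the elements that meet the circle until their diameter is at most $1/n$. This takes $O(n)$ bisections, and these elements contribute $O(1/n)$, because $\nabla u$ and $\sigma$ are bounded near the circle. Hence $N_{\min}(\eps)=O(\eps^{-2})$, and our method has the rate $1/2$.

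\section{Proofs}\label{sec:proofs}
We start with a local form of a theorem of Veeser \cite{Ve}.

\begin{lemma}\label{lem:int}
For every mesh $\cT$ and every $\phi\in H^1_0(\Omega)$ there is $I_\cT\phi\in V_\cT$ with
\[
h_K^{-2}\|\phi-I_\cT\phi\|_K^2+\|\nabla(\phi-I_\cT\phi)\|_K^2\lesssim\sum_{K'\in\widetilde K}\beta_{K'}(\phi)^2\qquad\forall K\in\cT .
\]
\end{lemma}
\begin{proof}
On each $K$ let $P$ be the minimizer in $\beta_K(\phi)$ that has the same mean as $\phi$. The Poincar\'e and trace inequalities give
\[
h_K^{-1}\|\phi-P\|_K+h_K^{-1/2}\|\phi-P\|_{\partial K}\lesssim\beta_K(\phi).
\]
Since $\phi$ has no jumps and vanishes on $\partial\Omega$, the jump of $P$ on a facet $F$ satisfies $h_F^{-1}\|[P]\|_F^2\lesssim\sum_{K'\supset F}\beta_{K'}(\phi)^2$. On a boundary facet the jump is the trace. Let $I_\cT\phi$ be obtained from $P$ by averaging at the interior Lagrange nodes and taking zero at the boundary nodes. By \cite{KP},
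\[
h_K^{-2}\|P-I_\cT\phi\|_K^2+\|\nabla(P-I_\cT\phi)\|_K^2\lesssim\sum_{F\cap K\ne\emptyset}h_F^{-1}\|[P]\|_F^2 .
\]
The triangle inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:est}}
Since $\nabla\cdot\sigma_h^*=-f_h$,
\begin{equation}\label{repr}
r(v;\phi)=(f-f_h,\phi)+(\sigma_h^*-A(\nabla v),\nabla\phi)\qquad\forall\phi\in H^1_0(\Omega).
\end{equation}
The Poincar\'e constant of a convex set $K$ is at most $h_K/\pi$ \cite{Be}, and $f-f_h$ has mean zero on each element. Hence
\[
r(v;\phi)\le\sum_{K\in\cT}\Big(\|A(\nabla v)-\sigma_h^*\|_K+\frac{h_K}\pi\|f-f_h\|_K\Big)\|\nabla\phi\|_K\le\alpha\eta\tn{\phi}.
\]
Taking $\phi=u-v$ and using \eqref{mono} gives $\tn{u-v}\le\eta$. Then
\[
\|\sigma-\sigma_h\|\le\Lambda\tn{u-v}+\|A(\nabla v)-\sigma_h\|\le2\Lambda\eta ,
\]
which proves \eqref{upper}.

For \eqref{eff} we recall the standard argument \cite{BS,Verf}. The field $\tau_z-\psi_zg$ is the smallest elementwise Raviart--Thomas field that has the boundary conditions of $\tau_z$, the divergence $-\psi_z(f_h+\nabla\cdot g)$ on each element, and the normal jump $-\psi_z[g\cdot n]$ on each interior facet of the patch. One such field is obtained by lifting each jump into an adjacent element and correcting the divergence by a conforming field on $\omega_z$. Scaling and summation over $z$ give the first of the bounds
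\begin{align*}
\|\sigma_h^*-g\|^2&\lesssim\sum_Kh_K^2\|f_h+\nabla\cdot g\|_K^2+\sum_{F\not\subset\partial\Omega}h_F\|[g\cdot n]\|_F^2\\
&\lesssim\|\sigma-g\|^2+\sum_Kh_K^2\|f-f_h\|_K^2 .
\end{align*}
The second is the bubble function estimate, which applies because $g$ is a piecewise polynomial and $-\nabla\cdot\sigma=f$. Now $\|g-\sigma_h\|=\tn{w}\le\Lambda\tn{u-v}$ and $\|A(\nabla v)-\sigma_h\|\le\Lambda\tn{u-v}+\|\sigma-\sigma_h\|$. This proves \eqref{eff}.

Choosing $P=v$, $q=\sigma_h$ and $p=f_h$ in \eqref{eK} and using \eqref{upper} gives $E(\cT)\lesssim\eta$. By C\'ea's estimate and Lemma~\ref{lem:int},
\begin{equation}\label{cea}
\tn{u-u_\cT}\lesssim E(\cT).
\end{equation}
With \eqref{alg} we obtain $\tn{u-v}\lesssim E(\cT)+\tn{w}$. Also $\|\sigma-\sigma_h\|\le\|\sigma-\Pi_\cT\sigma\|+\Lambda\tn{u-v}$. Inserting both bounds into \eqref{eff} proves \eqref{equiv}. \qed

\subsection{Proof of Lemma \ref{lem:mark}}
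Let $B$ be the set of the $b$ selected simplices, and let $\theta$ be the value of $\widetilde\mu$ at the last one. Since $\eta>0$, we have $\theta>0$. The weight of a child never exceeds that of its parent. Hence $\widetilde\mu\ge\theta$ on $B$, and $\widetilde\mu\le\theta$ on the partition $\mathcal Q$ obtained after the $b$ bisections.

For almost every $x$, the members of $B$ that contain $x$, if there are any, form the chain of some $K\in B$. Their reciprocals $1/\mu(S)$ sum to $1/\widetilde\mu(K)\le1/\theta$. Therefore
\[
b=\sum_{S\in B}\frac1{\mu(S)}\int_S\rho^2=\int_\Omega\rho(x)^2\sum_{S\in B,\ S\ni x}\frac1{\mu(S)}\,dx\le\frac{\eta^2}\theta .
\]

For $K\in\mathcal Q$ with $\mu(K)>0$ we have $1\le\theta\sum_S1/\mu(S)$, the sum running over the chain of $K$. Multiply by $\mu(K)$ and sum over those $K$ that lie in $U$. Since the elements of $\mathcal Q$ do not overlap,
\[
\sum_{K\in\mathcal Q\cap U}\mu(K)\le\theta\sum_{S\in U,\ \mu(S)>0}\frac1{\mu(S)}\sum_{K\in\mathcal Q,\ K\subset S}\mu(K)\le\theta\,\#U\le\frac{\#U}b\eta^2 .
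\]
Each element of $\cT'\cap U$ lies in an element of $\mathcal Q$. That element belongs to its chain, and hence to $U$. The lemma follows. \qed

\subsection{Proof of Theorem \ref{thm:opt}}
We need three lemmas. The first describes one refinement step. It says that the residual of $v$ is small on all test functions available to a competitor with few bisections, unless the Galerkin solution moves.

\begin{lemma}\label{lem:step}
Let $v\in V_\cT$, $\eta=\eta(\cT,v)>0$ and $\cT'=\REF(\cT,v,b)$. Let $\cP$ be a partition with $\#(\cB(\cP)\setminus\cB(\cT))\le n$, and put
\[
D=\tn{u_{\cT'}-v}+(n/b)^{1/2}\eta .
\]
Then, for all $\phi\in H^1_0(\Omega)$,
\begin{equation}\label{res}
|r(v;\phi-v)|\lesssim D\,\tn{\phi-v}+\eta\Big(\sum_{K\in\cP}\beta_K(\phi)^2\Big)^{1/2}.
\end{equation}
Moreover,
\begin{equation}\label{step}
E(\cT')^2\lesssim\big(D+E(\cP)\big)^2+\eta\big(D+E(\cP)\big).
\end{equation}
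\end{lemma}
\begin{proof}
Let $\cR=\cT'\cap\cB(\cP)$ be the set of elements of $\cT'$ that are subdivided in $\cP$. Every other element of $\cT'$ lies in an element of $\cP$. Let $\widetilde\cR$ be the set of elements of $\cT'$ that touch an element of $\cR$. We claim that
\begin{equation}\label{small}
\sum_{K\in\widetilde\cR}\mu(K)\lesssim\frac nb\,\eta^2 .
\end{equation}
By Lemma~\ref{lem:mark}, it suffices to show that the union $U$ of the chains of the elements of $\widetilde\cR$ has $\#U\lesssim n$.

Let $S$ lie in the chain of $K\in\widetilde\cR$, and let $K'\in\cR$ touch $K$. Let $T,T'\in\cT$ contain $K$ and $K'$, respectively. Then $T$ touches $T'$. As $\cT$ and $\cT'$ are conforming, $\vol K\simeq\vol K'$ and $\vol T\simeq\vol T'$. All members of the chain of $K'$ touch $S$ and belong to $\cB(\cP)\setminus\cB(\cT)$. Their volumes increase by factors of two from $\vol K'$ to $\vol T'$, whereas $\vol K\le\vol S\le\vol T$. Hence one of them has volume comparable to $\vol S$. By shape regularity, a given simplex is touched by only boundedly many bisection simplices of comparable volume. Thus $\#U\lesssim n$, and \eqref{small} follows.

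Now put $y=\phi-I_{\cT'}\phi$. Since $v$ is a polynomial on each $K\in\cT'$, we have $\beta_K(\phi)\le\|\nabla(\phi-v)\|_K$. Lemma~\ref{lem:int} therefore gives $\tn{I_{\cT'}\phi-v}\lesssim\tn{\phi-v}$. The Galerkin equations on $\cT'$ yield
\[
|r(v;I_{\cT'}\phi-v)|=\big|\big(A(\nabla u_{\cT'})-A(\nabla v),\nabla(I_{\cT'}\phi-v)\big)\big|\lesssim\tn{u_{\cT'}-v}\,\tn{\phi-v}.
\]
For $K\in\cT'$, the definition \eqref{rho} implies $h_K\|f-f_h\|_K+\|\sigma_h^*-A(\nabla v)\|_K\lesssim\mu(K)^{1/2}$, because $K$ lies in an element of $\cT$. By \eqref{repr} and Lemma~\ref{lem:int},
\begin{align*}
|r(v;y)|&\lesssim\sum_{K\in\cT'}\mu(K)^{1/2}\big(h_K^{-1}\|y\|_K+\|\nabla y\|_K\big)\\
&\lesssim\sum_{K\in\cT'}\beta_K(\phi)\Big(\sum_{K'\in\widetilde K}\mu(K')\Big)^{1/2}.
\end{align*}
By the Cauchy--Schwarz inequality and \eqref{small}, the terms with $K\in\cR$ contribute at most a multiple of $(n/b)^{1/2}\eta\tn{\phi-v}$. The other terms contribute at most a multiple of $\eta(\sum_{K\in\cP}\beta_K(\phi)^2)^{1/2}$. This proves \eqref{res}.

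Take $\phi=u$ in \eqref{res}. With \eqref{mono} and \eqref{upper} we obtain
\[
\tn{u-v}^2\lesssim\eta\big(D+E(\cP)\big).
\]
For $K\in\cR$, the choice $P=v$, $q=\sigma_h$, $p=f_h$ in \eqref{eK} gives $e(K)\lesssim\|\nabla(u-v)\|_K^2+\mu(K)$. The sum of $e(K)$ over the remaining elements of $\cT'$ is at most $E(\cP)^2$. Hence
\[
E(\cT')^2\lesssim E(\cP)^2+\tn{u-v}^2+(n/b)\eta^2 ,
\]
and \eqref{step} follows.
\end{proof}

The second lemma shows that the Galerkin solution cannot keep moving. It replaces the Pythagoras identity, which is not available under \eqref{mono}.

\begin{lemma}\label{lem:stall}
For every $\delta>0$ there is an integer $J$, depending only on $\delta$ and $\Lambda/\alpha$, with the following property. If $u_0,\dots,u_J$ are the Galerkin solutions in nested spaces $V_0\subset\dots\subset V_J$, then
\[
\tn{u_{j+1}-u_j}\le\delta\tn{u-u_0}\qquad\text{for some }j<J.
\]
\end{lemma}
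\begin{proof}
Let $P_j$ be the orthogonal projection onto $V_j$, so that $u_j=P_jZu_j$. Choose an integer $M$ with $\gamma=\kappa+2M^{-1/2}<1$, and let $J=M^s$.

Suppose that $[i_0,i_1]$ is an interval of indices whose length is divisible by $M$. Suppose also that $y\in V_{i_0}$ satisfies $\tn{u_j-y}\le R$ for all $j\in[i_0,i_1]$. Since $(P_{i_1}-P_{i_0})y=0$,
\[
\tn{(P_{i_1}-P_{i_0})Zy}\le\tn{P_{i_1}Zy-y}\le\tn{P_{i_1}(Zy-Zu_{i_1})}+\tn{u_{i_1}-y}\le2R .
\]
Divide the interval into $M$ equal parts. The corresponding increments of $P_jZy$ are mutually orthogonal. Hence one part $[j_0,j_1]$ satisfies $\tn{(P_{j_1}-P_{j_0})Zy}\le2RM^{-1/2}$. With $y'=P_{j_0}Zy\in V_{j_0}$ we obtain, for all $j\in[j_0,j_1]$,
\[
\tn{u_j-y'}\le\tn{P_j(Zu_j-Zy)}+\tn{(P_j-P_{j_0})Zy}\le\gamma R .
\]

Start with $[0,J]$, $y=u_0$ and $R=(1+\Lambda/\alpha)\tn{u-u_0}$, which is admissible by C\'ea's estimate. After $s$ steps we reach an interval $[j,j+1]$ with $\tn{u_{j+1}-u_j}\le2\gamma^sR$. It remains to take $s$ large enough.
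\end{proof}

From now on we consider the run of the algorithm with the stopping test removed, and write $u_\ell=u_{\cT_\ell}$. The actual run is an initial part of it.

If $E(\cT_\ell)>0$, then (1) ends, because $\tn{w}\to0$ while $\eta\gtrsim E(\cT_\ell)$. If $E(\cT_\ell)=0$, then \eqref{equiv} shows that $\eta\lesssim\tn{w}\to0$ in (1), so the actual run stops on this mesh at the latest. In this case we put $\eta_\ell=0$ and end the run there.

By \eqref{equiv} and \eqref{alg}, there is $\lambda_1>0$ such that, uniformly for $\lambda\le\lambda_1$,
\begin{equation}\label{basic}
\eta_\ell\simeq E(\cT_\ell),\qquad\tn{u_\ell-v_\ell}\le\lambda\eta_\ell/\alpha .
\end{equation}
In particular $\eta_{\ell'}\lesssim\eta_\ell$ for $\ell'\ge\ell$.

Let $0=\ell_0<\ell_1<\dots$ be the indices at which $\zeta$ is set in (2). We call the steps $\ell_i\le\ell<\ell_{i+1}$ \emph{phase $i$}, and put $\mathcal S_i=\cT_{\ell_i}$ and $\zeta_i=\eta_{\ell_i}$. Thus $\zeta_{i+1}\le\zeta_i/2$. If the run ends on a mesh with $E=0$, then that mesh ends the current phase. It serves as $\mathcal S_i$, with $\zeta_i=0$, for all later $i$.

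\begin{lemma}\label{lem:phase}
There are $\delta_0>0$ and $\lambda_0>0$ such that the following holds for $\lambda\le\lambda_0$. If $\zeta_i>0$ and $\cP$ is a partition with $E(\cP)\le\delta_0\zeta_i$, then phase $i$ is finite and
\[
\sum_{\ell_i\le\ell<\ell_{i+1}}b_\ell\lesssim\#\big(\cB(\cP)\setminus\cB(\mathcal S_i)\big).
\]
\end{lemma}
\begin{proof}
Let $n$ be the number on the right. If $n=0$, then $\mathcal S_i$ refines $\cP$, and $\zeta_i\lesssim E(\mathcal S_i)\le\delta_0\zeta_i$. For small $\delta_0\le1$ this is impossible, so $n\ge1$.

Let $\lambda\le\min(\lambda_1,\delta_0)$. Suppose that a step $\ell$ of the phase satisfies
\begin{equation}\label{good}
b_\ell\ge n/\delta_0^2,\qquad\tn{u_{\ell+1}-u_\ell}\le\delta_0\zeta_i .
\end{equation}
Apply Lemma~\ref{lem:step} with $\cT=\cT_\ell$ and $v=v_\ell$. By \eqref{basic} we have $\eta_\ell\lesssim\zeta_i$ and $D\lesssim\delta_0\zeta_i$. Hence \eqref{step} gives $\eta_{\ell+1}^2\le C_1\delta_0\zeta_i^2$, with $C_1$ independent of $\delta_0$ and $\lambda$. We fix $\delta_0\le1/(4C_1)$ and put $\lambda_0=\min(\lambda_1,\delta_0)$. Then any step that satisfies \eqref{good} is the last of its phase.

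The budgets in the phase are $1,2,4,\dots$. The first condition in \eqref{good} therefore holds after $j_0=\lceil\log_2(n/\delta_0^2)\rceil$ steps. By \eqref{cea}, $\tn{u-u_\ell}\lesssim\zeta_i$ for all $\ell\ge\ell_i$. Lemma~\ref{lem:stall} thus provides $J\lesssim1$ such that the second condition holds for one of any $J$ consecutive steps. The phase has at most $j_0+J$ steps, and its budgets sum to less than $2^{j_0+J}\lesssim n$.
\end{proof}

We can now prove the theorem. Since $E$ tends to zero under uniform refinement, Lemma~\ref{lem:phase} shows that every phase is finite. As $\zeta_{i+1}\le\zeta_i/2$, the actual run stops. The error bounds in (a) follow from \eqref{upper}.

We claim that there is a constant $C_*$ such that, for every partition $\cP$ and every $\ell$,
\begin{equation}\label{claim}
\eta_\ell>C_*E(\cP)\quad\Longrightarrow\quad N(\cT_{\ell+1})\le C_{\rm cl}\sum_{j\le\ell}b_j\lesssim N(\cP).
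\end{equation}
The first inequality is \eqref{closure}. For the second, let step $\ell$ belong to phase $I$, and let $i\le I$. Since $\eta_\ell\lesssim\zeta_i$, we can choose $C_*$ so that $E(\cP)\le\delta_0\zeta_i/2$. Since $E(\mathcal S_{i+M})\lesssim2^{-M}\zeta_i$, we can fix $M\lesssim1$ so that $E(\mathcal S_{i+M})\le\delta_0\zeta_i/2$.

Define the partition $\cP_i$ by
\[
\cB(\cP_i)=\cB(\cP)\cap\cB(\mathcal S_{i+M}).
\]
Each element of $\cP_i$ is an element of $\cP$ or of $\mathcal S_{i+M}$. Hence
\[
E(\cP_i)^2\le E(\cP)^2+E(\mathcal S_{i+M})^2\le\delta_0^2\zeta_i^2 .
\]
Applying Lemma~\ref{lem:phase} to $\cP_i$ for each $i\le I$ gives
\[
\sum_{j\le\ell}b_j\lesssim\sum_{i\le I}\#\Big(\cB(\cP)\cap\big(\cB(\mathcal S_{i+M})\setminus\cB(\mathcal S_i)\big)\Big)\le M\,N(\cP).
\]
The last step holds because the sets $\cB(\mathcal S_i)$ increase, so that each simplex is counted at most $M$ times. This proves \eqref{claim}.

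Since $N(\cT_\ell)<N(\cT_{\ell+1})$, part (b) is the contrapositive of \eqref{claim}. For part (a) there is nothing more to prove if $L=0$. Otherwise $\eta_{L-1}>\eps$, and we apply \eqref{claim} with $\ell=L-1$ to a partition that attains $N_{\min}(\eps/C_*)$.

It remains to prove (c). Put $X=\log(2+\eta(\cT_0,0)/\eps)$. We have $\eta_0\lesssim E(\cT_0)\lesssim\eta(\cT_0,0)$, so the actual run has $O(X)$ phases. Each has at most $\log_2(2\,\#\cT_L)$ steps, because $b_\ell\le\#\cT_{\ell+1}$. Thus $L\lesssim X\log(2\,\#\cT_L)$.

Let $G_\ell=\max(E(\cT_\ell),\eps)$ and $G_{-1}=\max(\eta(\cT_0,0),G_0)$. These numbers do not increase with $\ell$. By \eqref{upper}, \eqref{alg} and \eqref{basic}, the first iterate on $\cT_\ell$ satisfies $\tn{u_\ell-v}\lesssim G_{\ell-1}$. After $j$ updates we therefore have $\tn{w}\lesssim\kappa^jG_{\ell-1}$. A further update is made only if $\tn{w}>\lambda\eta\gtrsim\lambda G_\ell$. So at most $C_\lambda(1+\log(G_{\ell-1}/G_\ell))$ problems are solved on $\cT_\ell$. The logarithms telescope to $O(X)$, and (c) follows. \qed

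\subsection{Proof of Theorem \ref{thm:one}}
Put $n=N(\cT^*)+1$, $E^*=E(\cT^*)$ and $\phi=u_{\cT^*}$. Here $v_j=u_j$, and
\[
\|u-u_j\|_a^2=\|u-\phi\|_a^2+2r(u_j;\phi-u_j)-\|\phi-u_j\|_a^2 .
\]
Apply \eqref{res} with $\cP=\cT^*$. Its last term vanishes, because $\phi\in V_{\cT^*}$. Young's inequality then gives
\begin{equation}\label{one}
\|u-u_j\|_a^2\le\|u-\phi\|_a^2+C\Big(\tn{u_{j+1}-u_j}^2+\frac n{b_j}\eta_j^2\Big).
\end{equation}

By \eqref{claim} there is a first index $\ell'$ with $\eta_{\ell'}\le C_*E^*$, and $\sum_{j\le\ell'}b_j\lesssim n$. For $j\ge\ell'$ we have $\eta_j\lesssim E^*$. Fix $0<\vartheta<1$. Let $J$ be given by Lemma~\ref{lem:stall} with $\vartheta$ in place of $\delta$, and let $M=1+\lceil\log_2(1/\vartheta)\rceil$. Follow the run from $\ell'$ until the first of the following events:
\begin{itemize}
\item[(i)] $J$ consecutive steps with $b_j\ge n/\vartheta^2$ have been made;
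\item[(ii)] $M$ new phases have begun, or the estimator has become zero.
\end{itemize}
Until then at most $M+1$ phases are involved, and every budget is at most $2^J\max(b_{\ell'},2n/\vartheta^2)$. Within a phase the budgets form a geometric sequence. By \eqref{closure}, the mesh reached has $N\le C_\vartheta n$.

In case (i), Lemma~\ref{lem:stall} gives one of the $J$ steps with $\tn{u_{j+1}-u_j}\lesssim\vartheta E^*$, and we use \eqref{one}. In case (ii), the last index $j$ satisfies $\|u-u_j\|_a\lesssim\eta_j\lesssim\vartheta E^*$. In both cases
\[
\|u-u_j\|_a^2\le\|u-\phi\|_a^2+C\vartheta^2(E^*)^2
\]
for some $j$ with $N(\cT_j)\le C_\vartheta n$. The energy error does not increase under refinement, so the bound holds for all later indices. Choosing $\vartheta$ with $C\vartheta^2\le\delta$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:lower}}
Run the algorithm on $F$, with finest partition $\cP$ and output $v$. For each $K\in\cP$ choose $\chi_K\in H^1_0(K)$ orthogonal to $\pol_m$, scaled so that
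\[
\|\nabla\chi_K\|_K=\|F-\Pi_\cP F\|_K .
\]
Integration by parts shows that $\nabla\chi_K$ is orthogonal to $\pol_m^d$. Put $\chi=\sum_K\chi_K$ and $F^\pm=\Pi_\cP F\pm\nabla\chi$.

On each element of $\cP$, the fields $F$, $F^+$ and $F^-$ have the same moments and the same norm. Every simplex created by the algorithm is a union of such elements. The algorithm therefore behaves identically on all three fields and returns the same $v$. The solutions for $F^+$ and $F^-$ differ by $2\chi$, and both lie within $\eps$ of $v$. Hence
\[
\|F-\Pi_\cP F\|=\tn{\chi}\le\eps .
\]
The flux for the original data is $\sigma=\nabla u-F$. It thus lies within $2\eps$ of the piecewise polynomial $\nabla v-\Pi_\cP F$, with the gradient taken elementwise. Consequently $E(\cP)^2\le\eps^2+4\eps^2$, and $N(\cP)\ge N_{\min}(\sqrt5\,\eps)$. \qed

\end{document}
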